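\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Ga}{\Gamma}\newcommand{\bH}{\mathbf H}\newcommand{\bA}{\mathbf A}
\newcommand{\cD}{\mathcal D}\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
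\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Conf}{Conf}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator*{\holim}{holim}\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Arithmetic groups as retracts of moduli spaces of topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed, simply connected spin manifold of dimension at least $5$. We show that a reductive arithmetic group acting on $H_*(M;\Q)$ through diffeomorphisms has a finite-index subgroup $\Ga$ that is the monodromy of a topological $M$-bundle over $B\Ga$. Hence $B\Ga$ is a retract of a cover of $B\Homeo(M)$, and every nonzero cohomology class of $\Ga$, in any degree and with any coefficients, is a nontrivial characteristic class. For $M=\#_g(S^n\times S^n)$ this applies to finite-index subgroups of $\Sp_{2g}(\Z)$ and $\mathrm O_{g,g}(\Z)$. When $g$ is large these bundles cannot be smooth, and for odd $n$ we find a geometric cycle that is realized by topological bundles with a trivialized disk but by no smooth one.
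\end{abstract}

\maketitle

\section{Introduction}

For a closed oriented smooth manifold $M$, let $\Diff(M)$ be its group of orientation-preserving diffeomorphisms, and let $\bH_M$ be the Zariski closure of the image of $\Diff(M)\to\GL(H_*(M;\Q))$. Our main result builds fiber bundles from arithmetic subgroups of $\bH_M$.

\begin{thm}\label{thm:main}
Let $M$ be a closed, simply connected, smooth spin manifold of dimension $d\ge5$, and let $G<\bH_M$ be a connected reductive $\Q$-subgroup. Then there is a torsion-free arithmetic subgroup $\Ga<G(\Q)$ and a topological fiber bundle
\[M\to E\to B\Ga\]
whose monodromy on $H_*(M;\Q)$ is the inclusion of $\Ga$. The bundle is smooth in the complement of a section, and this complement contains a trivial $D^d$-subbundle.
\end{thm}

Write $\Homeo^\Ga(M)$ for the group of homeomorphisms that act on $H_*(M;\Q)$ by an element of $\Ga$, and use the same notation for other automorphism groups. Theorem \ref{thm:main} says that $\alpha:B\Homeo^\Ga(M)\to B\Ga$ has a section up to homotopy. One can always take $G$ to be a Levi subgroup of the identity component of $\bH_M$. For example, $G=\SL_g$ is allowed for $\#_g(S^n\times S^{n+1})$ with $n\ge2$, and $G=\SO(3,19)$ is allowed for $K3\times S^2$.

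The basic example is $W_g=\#_g(S^n\times S^n)$. Set $W_{g,1}=W_g\setminus\intr D^{2n}$. The image $G_g$ of $\Diff(W_g)$ in $\GL_{2g}(\Z)$ has finite index in $\Sp_{2g}(\Z)$ for $n$ odd and in $\mathrm O_{g,g}(\Z)$ for $n$ even.

\begin{cor}\label{cor:Wg}
Fix $n\ge3$ and $g\ge1$, and consider $\alpha:B\Homeo_\partial^\Ga(W_{g,1})\to B\Ga$.
\begin{enumerate}
\item[(a)] For some finite-index $\Ga<G_g$, the map $\alpha$ has a section up to homotopy. So $\alpha^*$ is split injective on cohomology with coefficients in any $\Ga$-module.
\item[(b)] For every subgroup $\Ga<G_g$, the map $\alpha^*$ is injective on rational cohomology in all degrees.
\end{enumerate}
The same holds for $\Homeo^\Ga(W_g)$. The statements about cohomology also hold for these groups with the discrete topology.
\end{cor}

Both parts fail for diffeomorphisms.

\begin{thm}\label{thm:smooth}
Fix $n\ge3$, and let $\Ga<G_g$ be any subgroup of finite index.
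\begin{enumerate}
\item[(a)] If $g$ is sufficiently large in terms of $n$, then no oriented smooth $W_g$-bundle over $B\Ga$ has the inclusion of $\Ga$ as its monodromy.
\item[(b)] If $n$ is odd and $g\ge70n^2$, then $H^*(\Ga;\Q)\to H^*(B\Diff_\partial^\Ga(W_{g,1});\Q)$ has a nonzero kernel in degree $2\lfloor g/4\rfloor^2$. The kernel pairs nontrivially with a compact geometric cycle.
\end{enumerate}
\end{thm}

We now compare these results with earlier work.

Tshishiku \cite{Tsh21} proposed the unstable cohomology of arithmetic groups as a source of characteristic classes. He used geometric cycles to make $H^g(\Ga;\Q)$ arbitrarily large for $\Ga<\mathrm O_{g,g}(\Z)$. In an appendix, Krannich proved that $H^*(\Ga;\Q)$ injects into $H^*(B\Diff^\Ga_\partial(W_{g,1});\Q)$ in a range of degrees that never exceeds $2n-4$. So these cycles give characteristic classes when $2n\ge g+4$. Corollary \ref{cor:Wg} removes every restriction on the degree for topological bundles. Theorem \ref{thm:smooth}(b) shows that some restriction is necessary for smooth ones.

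Berglund--Zeman \cite{BZ22} proved rational injectivity in all degrees for \emph{fibrations} with simply connected finite fiber, and Berglund--Stoll \cite{BS25} gave rational models of the same kind for \emph{block} bundles. Block bundles approximate fiber bundles only in a range of degrees. Beyond that range, Kupers--Randal-Williams \cite{KuRW20} proved that the rational cohomology of the Torelli group of $W_{g,1}$ is algebraic. Krannich--Kupers \cite{KK25} obtained rational splitting theorems for identity components of homeomorphism groups of $2$-connected manifolds. All of these results are rational, whereas Theorem \ref{thm:main} produces a bundle over $B\Ga$ itself.

On fundamental groups, Theorem \ref{thm:main} lifts $\Ga$ to the topological mapping class group. This is related to Mezher's theorem \cite{Mez24} that this group is residually finite for $2$-connected high-dimensional manifolds. The smooth mapping class group of $W_g$ need not be residually finite \cite{KrRW20}, which gives a torsion obstruction to smooth sections for certain odd $n$. The obstruction in Theorem \ref{thm:smooth}(a) is rational and applies to all $n\ge3$.

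Our proof gives no useful bound on the index of $\Ga$. It also does not cover non-spin manifolds or dimension $4$; see Question \ref{qu}.

\vspace{.1in}
{\bf About the proof of Theorem \ref{thm:main}.} Put $V=M\setminus\{x\}$. A smooth $V$-bundle compactifies to a topological $M$-bundle. This is a form of the Alexander trick used by Weiss \cite{Wei21}. Over a base of bounded dimension, embedding calculus reduces the construction of a $V$-bundle to the construction of an action on a \emph{finite} diagram of truncated, simply connected spaces. These spaces are framed configuration spaces of $V$.

The main step is to construct such an action. We model the diagram by lattices and integer-valued polynomial maps, extending Ekedahl's models for single spaces \cite{Eke02}. We then represent each homotopy automorphism by a strict, triangular polynomial automorphism. These have a Zariski closure, which is a linear algebraic group, and a congruence subgroup of a Levi factor preserves the lattices. The use of a Levi factor is the integral counterpart of an argument in rational homotopy theory that goes back to Sullivan \cite{Sul77} and is developed in \cite{BZ22}.

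\vspace{.1in}
{\bf Section outline.} Section \ref{sec:numerical} constructs actions on finite diagrams and involves no manifolds. Section \ref{sec:bundles} turns these actions into bundles and proves Theorem \ref{thm:main}. Section \ref{sec:app} deduces Corollary \ref{cor:Wg} and proves Theorem \ref{thm:smooth}.

\section{Actions of arithmetic groups: numerical models}\label{sec:numerical}

Fix a finite poset $P$. A \emph{diagram} is a covariant functor on $P$. For a diagram $X$ of spaces, $\Aut(X)$ denotes its automorphisms in the $\infty$-category of diagrams. We write $\tau_t$ for Postnikov truncation. The goal of this section is the following theorem.

\begin{thm}\label{thm:action}
Let $X$ be a diagram of simply connected spaces whose homotopy groups are finitely generated and vanish above degree $t$. Fix $p_0,p_1\in P$, an integer $e\le t$, and a subgroup $\Delta<\pi_0\Aut(X)$. Let $\bH$ be the Zariski closure of the image of $\Delta$ in $\GL(H_{\le e}(X(p_0);\Q))$, and let $G<\bH$ be a connected reductive $\Q$-subgroup.

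Then there is a torsion-free arithmetic subgroup $\Ga<G(\Q)$ that acts strictly on a diagram of simplicial sets $Y\simeq X$. The induced action on $H_{\le e}(Y(p_0);\Q)$ is the given one, and $\Ga$ fixes a vertex of $Y(p_1)$.
\end{thm}

\subsection{Numerical cochains.}
In this section a \emph{lattice} is a finitely generated free abelian group. A map between lattices is \emph{numerical} if it is given by polynomials with rational coefficients. A diagram $Y$ of simplicial sets is \emph{numerical} if each set $Y(p)_j$ of simplices is a lattice and all structure maps are numerical. We use normalized cochains throughout, and call a cochain numerical if it is a numerical function of the simplex.

\begin{thm}[Ekedahl {\cite[\S2]{Eke02}}]\label{thm:ekedahl}
Let $S_t\to\cdots\to S_1=\mathrm{pt}$ be a tower of principal twisted Cartesian products with numerical twisting functions. Suppose that the fiber of $S_n\to S_{n-1}$ is the Dold--Kan construction on an injective map of lattices placed in degrees $n+1$ and $n$. Then the inclusion of the numerical cochains of $S_t$ into all integral cochains is a quasi-isomorphism.
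\end{thm}

To apply this to diagrams we resolve the coefficients. For $q\in P$ and a lattice $L$, let $L^q$ be the diagram with value $L$ at $p\le q$ and $0$ elsewhere. It satisfies $\Hom(A,L^q)=\Hom(A(q),L)$.

\begin{lem}\label{lem:resolution}
Let $\pi$ be a diagram of finitely generated abelian groups. There is a bounded cochain complex $J$ of diagrams, in degrees $\ge-1$, whose terms are finite sums of diagrams $L^q$ and whose only cohomology is $H^0(J)=\pi$. The action of $\Aut(\pi)$ on $\pi$ lifts to an action on $J$.
\end{lem}

\begin{proof}
Choose $m\ge1$ so that every $m\pi(p)$ is torsion-free. Set $\bar\pi=\pi/m\pi$, and let $\Z[\bar\pi]$ be the objectwise free abelian group on the finite set $\bar\pi$. Then
\[A_0=\pi\times_{\bar\pi}\Z[\bar\pi]\qquad\text{and}\qquad A_1=\ker(\Z[\bar\pi]\to\bar\pi)\]
are diagrams of lattices, and $0\to A_1\to A_0\to\pi\to0$ is exact.

A diagram $A$ of lattices has the finite cobar resolution with terms
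\[R^s(A)=\bigoplus_{q_0<\cdots<q_s}A(q_s)^{q_0}.\]
Indeed, the value of this complex at $p$ computes the derived limits of $A$ over the poset $P_{\ge p}$, which has an initial object. Let $J$ be the cone of $R(A_1)\to R(A_0)$. Each step is natural for automorphisms of $\pi$.
\end{proof}

For a diagram $Y$ of simplicial sets, let $C^*(Y;J)$ be the Hom complex of natural maps from the chains of $Y$ to $J$. An $n$-cochain is a family of natural maps $Y_j\to J^{n-j}$ that vanish on degenerate simplices. Since $C^*(Y;L^q)=C^*(Y(q);L)$, this complex computes the cohomology $H^*(Y;\pi)$ of the diagram. If $Y$ is numerical, the numerical cochains form a subcomplex $C^*_{\rm num}(Y;J)$.

\subsection{A numerical Postnikov tower.}
For $n\ge2$ and a cocycle $\kappa\in C^{n+1}(Y;J)$, define a diagram $Y[\kappa]$ by
\[Y[\kappa](p)_j=\{(y,a)\in Y(p)_j\times C^n(\Delta^j;J(p)):\delta a=y^*\kappa\}.\]
This is the pullback along $\kappa$ of the path fibration over the standard model of $K(\pi,n+1)$.

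We use Postnikov theory for diagrams in the following form. The diagram $K(\pi,n+1)$ classifies maps with fiber $K(\pi,n)$ together with an identification of the $n$-th homotopy groups of the fibers with $\pi$ \cite[\S7.2.2]{Lur09}. In terms of cochains, this gives two facts.
\begin{enumerate}
\item[(P1)] Every such map to $Y$ is equivalent to some $Y[\kappa]\to Y$, and $\kappa$ can be any representative of the $k$-invariant.
\item[(P2)] Every equivalence $Y[\kappa]\to Y[\kappa']$ over $Y$ that induces the identity on $\pi$ is homotopic to a translation $(y,a)\mapsto(y,a+y^*c)$ with $\delta c=\kappa'-\kappa$. Changing $c$ by a coboundary does not change the homotopy class.
\end{enumerate}

The map $\delta:C^n(\Delta^j;J(p))\to Z^{n+1}(\Delta^j;J(p))$ is a surjection of lattices, because $H^{n+1}(J(p))=0$. A linear section of it identifies $Y[\kappa](p)_j$ with $Y(p)_j\times Z^n(\Delta^j;J(p))$. So $Y[\kappa]$ is numerical whenever $Y$ and $\kappa$ are.

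Let $X$ be as in Theorem \ref{thm:action}, and let $J_n$ be the resolution of $\pi_n(X)$ given by Lemma \ref{lem:resolution}.

\begin{prop}\label{prop:model}
There are numerical diagrams $Y_1=\mathrm{pt}$ and $Y_n=Y_{n-1}[\kappa_n]$, with $\kappa_n\in C^{n+1}_{\rm num}(Y_{n-1};J_n)$, that model the Postnikov tower of $X$. For all $n$ and $p$, numerical cochains compute $H^*(Y_n(p);\Z)$. Moreover, $C^*_{\rm num}(Y_n;J)\to C^*(Y_n;J)$ is a quasi-isomorphism for every $J$ as in Lemma \ref{lem:resolution}.
\end{prop}

\begin{proof}
The last assertion follows from the one before it by filtering $J$ by degree. We prove the rest by induction, together with the following claim. Each $Y_n(p)$ is numerically isomorphic to a product $S_n\times K_n$, where $S_n$ is as in Theorem \ref{thm:ekedahl} and $K_n$ is a simplicial lattice with a linear contraction. The claim and Theorem \ref{thm:ekedahl} imply that numerical cochains compute $H^*(Y_n(p);\Z)$.

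Suppose $Y_{n-1}$ has been constructed. Then the $k$-invariant of $\tau_nX\to\tau_{n-1}X$ has a numerical representative $\kappa_n$, and $Y_n=Y_{n-1}[\kappa_n]$ models $\tau_nX$ by (P1).

To check the claim, fix $p$. Split the complex of lattices $J_n(p)$ as $J'\oplus J''$, where $J'$ is an injective map in degrees $-1$ and $0$, and $J''$ is contractible. The $J''$-component of $\kappa_n$ is the coboundary of a numerical cochain. The $J'$-component on $S_{n-1}\times K_{n-1}$ is numerically cohomologous to a cocycle $\kappa'$ pulled back from $S_{n-1}$. Translating by these cochains gives a numerical isomorphism
\[Y_n(p)\cong S_{n-1}[\kappa']\times K_{n-1}\times Z^n(\Delta^\bullet;J'').\]
The first factor is a twisted product of the kind in Theorem \ref{thm:ekedahl}. The other two factors are linearly contractible.
\end{proof}

Set $Y=Y_t$, and fix a vertex $y_*$ of $Y(p_1)$. In the definition of $Y_n(p)_j$, the cochain $a$ is a function on the faces of $\Delta^j$ of dimension at most $n+1$. The equation $\delta a=y^*\kappa_n$ involves faces of dimension at most $n+2$. Hence $Y$ is $(t+2)$-coskeletal.

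\subsection{Triangular automorphisms.}
Call an automorphism $\phi=\phi_t$ of $Y$ \emph{triangular} if it belongs to a system of automorphisms $\phi_n$ of $Y_n$ of the form
\begin{equation}\label{eqn:triangular}
\phi_n(y,a)=\big(\phi_{n-1}(y),\ \beta_na+y^*c_n\big),\qquad \delta c_n=\phi_{n-1}^*\kappa_n-\beta_n\kappa_n,
\end{equation}
where $\beta_n\in\Aut(\pi_nX)$ and $c_n\in C^n_{\rm num}(Y_{n-1};J_n)$. These automorphisms form a group.

\begin{lem}\label{lem:triangular}
Every $f\in\pi_0\Aut(Y)$ is represented by a triangular automorphism that fixes $y_*$.
\end{lem}

\begin{proof}
Suppose that $\phi_{n-1}$ represents $\tau_{n-1}f$ and fixes the image of $y_*$. Let $\beta_n=\pi_n(f)$. After choosing a homotopy from $\tau_{n-1}f$ to $\phi_{n-1}$, the map $\tau_nf$ determines an equivalence
\[Y_{n-1}[\beta_n\kappa_n]\to Y_{n-1}[\phi_{n-1}^*\kappa_n]\]
over $Y_{n-1}$ that is the identity on $\pi_n$. By (P2) it is a translation by some cochain $c_n$. Since $\delta c_n$ is numerical, Proposition \ref{prop:model} lets us make $c_n$ numerical by adding a coboundary. Now (\ref{eqn:triangular}) defines a representative $\phi_n$ of $\tau_nf$.

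Let $(y,a)$ be the image of $y_*$ in $Y_n(p_1)$. Then $\phi_n(y,a)=(y,a')$, where $a'-a$ is an $n$-cocycle of $J_n(p_1)$. As $n\ge2$, we have $a'-a=\delta z$ for some $z\in J_n^{n-1}(p_1)$. The map $\lim_PL^q\to L^q(p_1)$ is always surjective. So $z$ extends to a cochain $\tilde z\in C^{n-1}(\mathrm{pt};J_n)$, which we pull back to $Y_{n-1}$. Replacing $c_n$ by $c_n-\delta\tilde z$ makes $\phi_n$ fix $(y,a)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:action}.}
We may assume that $\Delta$ is finitely generated. To see this, choose a finitely generated subgroup whose Zariski closure in $\bH$ has maximal dimension, and let $\bH'$ be the identity component of that closure. By maximality, each element of $\Delta$ normalizes $\bH'$ and has finite order modulo $\bH'$. Since $\Delta$ preserves a lattice in homology, its image in $\bH/\bH'$ is a torsion subgroup of an arithmetic group, and so is finite. Adding finitely many generators therefore gives a dense subgroup.

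{\bf The algebraic group.} Represent generators of $\Delta$ by triangular automorphisms that fix $y_*$, and let $\tilde\Delta$ be the group they generate. For $j\le t+2$, let $\cO(p,j)$ be the ring of rational polynomial functions on $Y(p)_j$.

Write a point of $Y(p)_j$ as $(z_2,\dots,z_t)$ according to the stages of the tower. A triangular automorphism sends $z_n$ to a linear function of $z_n$ plus a polynomial in $z_2,\dots,z_{n-1}$. Give the coordinates of $z_n$ a positive weight $w_n$. Choose the weights inductively so that, for the generators and their inverses, these polynomials have weight at most $w_n$. Then $\tilde\Delta$ preserves the filtration of $\cO(p,j)$ by weight, whose terms are finite-dimensional. Choose a term $R(p,j)$ that contains all coordinate functions. Define $\bA$ as the Zariski closure of $\tilde\Delta$ in $\prod_{p,\,j\le t+2}\GL(R(p,j))$.

The kernel of $\operatorname{Sym}R(p,j)\to\cO(p,j)$ is invariant under $\tilde\Delta$, hence under $\bA$. So $\bA$ acts algebraically on the affine spaces $Y(p)_j\otimes\Q$ for $j\le t+2$. By density, this action commutes with all structure maps and fixes $y_*$.

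By Proposition \ref{prop:model}, the cosimplicial ring $\cO(p_0,\bullet)$ computes $H^{\le e}(Y(p_0);\Q)$. Dualizing, we obtain an algebraic representation $\rho$ of $\bA$ on $H_{\le e}(Y(p_0);\Q)$. It extends the action of $\tilde\Delta$, so its image is $\bH$.

{\bf The congruence subgroup.} In coordinates, the action of $h\in\bA$ on $Y(p)_j\otimes\Q$ has the form
\[h\cdot y=y+\sum_\nu f_\nu(h)\,y^\nu.\]
Here $y^\nu$ runs over finitely many monomials, and each $f_\nu$ is a vector of regular functions on $\bA$ that vanish at the identity. Only finitely many pairs $(p,j)$ are involved. So all the $f_\nu$ take integer values on some congruence subgroup $\Lambda<\bA(\Q)$, which we may take to be torsion-free.

Thus $\Lambda$ acts on the lattices $Y(p)_j$ for $j\le t+2$. Since $Y$ is $(t+2)$-coskeletal, $\Lambda$ acts on $Y$. It fixes $y_*$ and acts on $H_{\le e}(Y(p_0);\Q)$ through $\rho$.

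{\bf The Levi factor.} The identity component of $\rho^{-1}(G)$ has a Levi decomposition over $\Q$ \cite{Mos56}. Its unipotent radical maps trivially to the reductive group $G$, so a Levi factor maps onto $G$. That factor has a connected normal $\Q$-subgroup $G'$ for which $\rho:G'\to G$ is an isogeny.

The torsion-free group $\Lambda\cap G'(\Q)$ maps injectively to $G(\Q)$. Its image $\Ga$ is arithmetic, since surjections of algebraic groups preserve arithmeticity \cite[Thm.\ 6]{Bor66}. The resulting action of $\Ga$ on $Y$ has the required properties. \qed

\section{Bundles over $B\Ga$}\label{sec:bundles}

Let $M$ be as in Theorem \ref{thm:main}. Write $W$ for the complement of an open disk in $M$, and identify $V=M\setminus\{x\}$ with $\intr W$. In \S\ref{sec:presheaves} and \S\ref{sec:convergence} we approximate $B\Diff(V)$ by automorphisms of presheaves. In \S\ref{sec:poset} we replace these presheaves by finite diagrams, and in \S\ref{sec:proof} we apply Theorem \ref{thm:action}.

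\subsection{Presheaves on disks.}\label{sec:presheaves}
For a $d$-manifold $U$ without boundary, let $\cO_k(U)$ be the poset of open subsets diffeomorphic to a disjoint union of at most $k$ copies of $\R^d$. The Taylor approximations to the space of smooth embeddings in a $d$-manifold $N$ without boundary are
\[T_k\Emb(U,N)=\holim_{U'\in\cO_k(U)}\Emb(U',N).\]
Compact sources are identified with their interiors. We use two results about these spaces.
\begin{enumerate}
\item[(E1)] If $m\ge k$ and $A_0,\dots,A_m\subset U$ are disjoint closed sets, then $T_k\Emb(U,N)$ is the homotopy limit of the spaces $T_k\Emb(U\setminus\bigcup_{i\in S}A_i,N)$ over nonempty $S\subset\{0,\dots,m\}$ \cite[\S6]{Wei99}.
\item[(E2)] If $U$ is built from handles of index at most $d-3$, then $\Emb(U,N)\to T_k\Emb(U,N)$ is $(k+4-d)$-connected for every $N$ \cite[Cor.\ 2.5]{GW99}, \cite{GK15}.
\end{enumerate}

To work with simply connected spaces we use spin structures. Let $\Emb^s(U,N)$ be the space of embeddings with a lift of the derivative to the spin frame bundles, and define $\Diff^s(V)$ similarly. The map $\Emb^s\to\Emb$ is pulled back from a map between spaces of bundle maps, and those are polynomial functors of degree at most $1$. Hence each homotopy fiber of $\Emb^s\to T_k\Emb^s$ is a homotopy fiber of $\Emb\to T_k\Emb$, compatibly with $k$.

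Let $\cD_k$ be the topological category whose objects are a point $*$ and the spin manifolds $\R^d\times\{1,\dots,m\}$ for $1\le m\le k$. Morphisms between the latter are spin embeddings. The space of morphisms from $*$ to any object $U$ is $U$ itself, and there are no other morphisms to $*$. All morphism spaces have the homotopy type of finite complexes.

A spin $d$-manifold $U$ defines a presheaf $E^k_U=\Emb^s(-,U)$ on $\cD_k$, with $E^k_U(*)=U$. Its value on $m$ disks is equivalent to a principal $\Spin(d)^m$-bundle over the ordered configuration space $\Conf_m(U)$. In particular, the values of $E_V^k$ are simply connected and have finitely generated homotopy groups.

The next lemma is a variant of the description of the tower in \cite{BW13}.

\begin{lem}\label{lem:presheaf}
There are equivalences $\Map(E_V^k,E_V^k)\simeq T_k\Emb^s(V,V)$, compatible with $k$ and with the maps from $\Emb^s(V,V)$. For fixed $k$, the connectivity of $B\Aut(E_V^k)\to B\Aut(\tau_tE_V^k)$ tends to infinity with $t$.
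\end{lem}

\begin{proof}
For $m\le k$, the sets $\Conf_m(U')$ with $U'\in\cO_k(V)$ cover $\Conf_m(V)$. Those $U'$ that contain a given configuration form a cofiltered poset. So $E^k_V\simeq\hocolim_{U'}E^k_{U'}$ by \cite[Thm.\ A.3.1]{Lur17}. The first assertion now follows from the Yoneda lemma.

If $A_0,\dots,A_k\subset U$ are disjoint closed sets, every configuration of at most $k$ points misses one of them. So $E_U^k$ is the homotopy colimit of the presheaves associated to $U\setminus\bigcup_{i\in S}A_i$, for $S\ne\varnothing$. Take the $A_i$ to be parallel copies of the cocores of the handles of top index. If that index is $0$ and $U$ has more than $k$ components, take the $A_i$ to be components. By induction, $E_V^k$ is built from representable presheaves by finitely many finite colimits. Therefore
\[\End(E_V^k)\to\Map(E_V^k,\tau_tE_V^k)\simeq\End(\tau_tE_V^k)\]
is $(t-c)$-connected for a constant $c$ independent of $t$. Restricting to invertible components proves the second assertion.
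\end{proof}

\subsection{Convergence.}\label{sec:convergence}
If $M$ is not $2$-connected, then $W$ may need handles of index $d-2$, and (E2) does not apply. Krannich--Kupers \cite{KK24a,KK24b} treat such handles by comparison with a disk, and they prove convergence of the limit of the tower. We need a statement about its finite stages, so we carry out their comparison in that form.

Suppose a space $Z$ maps compatibly to the terms of a tower $\cdots\to Z_2\to Z_1$. A \emph{modulus} for the tower is a function $\mu(i,k)\ge k$, defined for $i\ge0$ and $k\ge1$, with the following property. Every map from $S^{i-1}$ to a homotopy fiber of $Z\to Z_{\mu(i,k)}$ extends over $D^i$ in the corresponding homotopy fiber of $Z\to Z_k$. For $i=0$ this says that the latter fiber is nonempty.

\begin{prop}\label{prop:convergence}
For every $d$-manifold $N$ without boundary, the tower $T_k\Emb(W,N)$ under $\Emb(W,N)$ has a modulus.
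\end{prop}

\begin{proof}
As $M$ is simply connected and $d\ge5$, it has a handle decomposition with one $0$-handle and no $1$-handles. Let $K$ be the union of the $0$-handle and the $2$-handles. The attaching circles form an unlink, and the framings are trivial because $M$ is spin. So $K\cong\natural_b(S^2\times D^{d-2})$. Embed $K$ in $S^d$ with complement $C^0=\natural_b(S^{d-3}\times D^3)$, and set $C=M\setminus\intr K$. Both $C$ and $C^0$ are built from handles of index at most $d-3$.

Remove the $0$-handle from $M$ and from $S^d$. This gives
\[W=C\cup H\qquad\text{and}\qquad W^0=C^0\cup H\cong D^d.\]
Here $H=\bigsqcup_bD^{d-2}\times D^2$ is the union of the $2$-handles, now viewed as $(d-2)$-handles. It is attached to $\partial C=\partial K=\partial C^0$ in the same way in both cases.

Choose disjoint disks $B_0,B_1,\dots$ in the interior of $D^{d-2}$. For a finite set $S$, let $H_S$ be obtained by removing $\intr(B_i)\times D^2$ from each handle for all $i\in S$. Put $W_S=C\cup H_S$. If $S\ne\varnothing$, then $W_S$ is obtained from $C$ by attaching $b(|S|-1)$ handles of index $d-3$, so (E2) applies to it. Define
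\[Q_m=\holim_{\varnothing\ne S\subset\{0,\dots,m\}}\Emb(W_S,N),\qquad
Z_{m,k}=\holim_{\varnothing\ne S\subset\{0,\dots,m\}}T_k\Emb(W_S,N).\]
By (E1) and (E2),
\begin{equation}\label{eqn:compare}
T_k\Emb(W,N)\simeq Z_{m,k}\ \text{ for }m\ge k,\qquad Q_m\to Z_{m,k}\ \text{ is }(k+4-d-m)\text{-connected}.
\end{equation}
Write $F(-)$ for a homotopy fiber of the map from $\Emb(W,N)$ to the indicated space. The same definitions and statements apply to $W^0$.

\emph{Step 1: for $W^0$, the tower $Q_m$ has a modulus that is independent of the target.} Given $i$ and $m$, let $k=m+i+d$. Since $W^0$ is a disk, $\Emb(W^0,N)\simeq Z_{k,k}$. So the composite
\[F(Q_k)\to F(Q_m)\to F(Z_{m,k})\]
factors through the contractible space $F(Z_{k,k})$. By (\ref{eqn:compare}) the second map is $i$-connected. Hence $\mu(i,m)=m+i+d$ is a modulus.

\emph{Step 2: the same $\mu$ is a modulus for the tower $Q_m$ of $W$.} By isotopy extension, each restriction $\Emb(W_S,N)\to\Emb(C,N)$ is a fibration. Fix $c\in\Emb(C,N)$, and put $N'=N\setminus\intr c(C)$. The fiber over $c$ is equivalent, naturally in $S$, to the space $\Emb_\partial(H_S,N')$ of embeddings that are standard along the attaching region. Over a point of $Q_m$ lying above $c$, the space $F(Q_m)$ is therefore a homotopy fiber of
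\[\Emb_\partial(H,N')\to\holim_{\varnothing\ne S\subset\{0,\dots,m\}}\Emb_\partial(H_S,N').\]
The same tower arises from $W^0$, the target $N'\cup_{\partial K}C^0$, and the inclusion of $C^0$. So Step 1 applies.

\emph{Step 3: return to the Taylor tower.} Given $i$ and $k$, set $m=\mu(i,k)$ and $k'=m+i+d$. By (\ref{eqn:compare}), the map $Q_m\to Z_{m,k'}$ is $(i+1)$-connected. A map $S^{i-1}\to F(T_{k'}\Emb)$ gives a map to $F(Z_{m,k'})$, and this lifts up to homotopy to $F(Q_m)$ for a suitable base point. The lift extends over $D^i$ in $F(Q_k)$, and hence in $F(Z_{k,k})\simeq F(T_k\Emb)$.
\end{proof}

\begin{prop}\label{prop:lift}
For every $r$ there is a $k$ with the following property. If $B$ is a CW complex of dimension at most $r$, then every map $B\to B\Aut(E_V^k)$ lifts to $B\Diff^s(V)$ up to homotopy after composition with the projection to $B\Aut(E^1_V)$.
\end{prop}

\begin{proof}
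We first identify $\Diff(V)$ with the space of self-embeddings of $V$ that are homotopy equivalences. Let $W'\subset V$ be the complement of an open collar. Restriction $\Emb(V,V)\to\Emb(W',V)$ is a weak equivalence. Restriction $\Diff(V)\to\Emb(W',V)$ is a fibration onto a union of components. Its fiber $\Diff_\partial(S^{d-1}\times[0,\infty))$ is contractible, as one sees by sliding to infinity.

If $f:W'\to V$ is an embedding and a homotopy equivalence, then the region between $f(\partial W')$ and a sphere far out in the end of $V$ is a simply connected $h$-cobordism between standard spheres. It is a product: use the $h$-cobordism theorem for $d\ge6$, and for $d=5$ cap it off and use that every homotopy $5$-sphere is standard. So $f$ extends to a diffeomorphism of $V$. This proves the identification, and it also holds for spin embeddings.

An embedding that induces an automorphism of $E_V^k$ is a homotopy equivalence, by evaluation at $*$. So the homotopy fibers of $\Diff^s(V)\to\Aut(E_V^k)$ are homotopy fibers of $\Emb^s(V,V)\to\End(E_V^k)$. By Lemma \ref{lem:presheaf} and Proposition \ref{prop:convergence}, the tower $\Aut(E^k_V)$ under $\Diff^s(V)$ has a modulus.

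Let $\Phi_k$ be the homotopy fiber of $B\Diff^s(V)\to B\Aut(E_V^k)$. Its components are the cosets of the image of $\pi_0\Diff^s(V)$ in $\pi_0\Aut(E_V^k)$. Its loop space is the homotopy fiber of $\Diff^s(V)\to\Aut(E_V^k)$ over the identity. Thus, for $k'$ large in terms of $i$ and $k$, a sphere $S^{i-1}\to\Phi_{k'}$ first moves into the base component at an intermediate stage and then becomes null-homotopic in $\Phi_k$. So the tower of classifying spaces also has a modulus, say $\mu$.

Put $k_{r+1}=1$ and $k_i=\mu(i,k_{i+1})$, and start with a map $B\to B\Aut(E_V^{k_0})$. After projecting from stage $k_i$ to stage $k_{i+1}$, a lift over the $(i-1)$-skeleton extends over the $i$-skeleton. So $k=k_0$ works.
\end{proof}

\subsection{Reduction to a finite poset.}\label{sec:poset}
Let $\cS_{\le t}$ be the $\infty$-category of $t$-truncated spaces.

\begin{lem}\label{lem:poset}
Let $\cC$ be a topological category with finitely many objects, whose morphism spaces have the homotopy type of finite complexes. For each $t$ there is a finite poset $P$ and a functor of $\infty$-categories $u:P\to\cC$ such that
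\[u^*:\Fun(\cC,\cS_{\le t})\to\Fun(P,\cS_{\le t})\]
has a left inverse $\lambda$, defined on a full subcategory that contains its essential image. For each $c\in\cC$ there is $p\in P$ with $u(p)\simeq c$ such that $(\lambda Y)(c)\simeq Y(p)$ naturally in $Y$.
\end{lem}

\begin{proof}
Let $h$ be the reflection onto $\infty$-categories with $t$-truncated mapping spaces. We claim that $h\cC$ is compact among these.

For such an $\infty$-category $\cB$, the space of functors $\cC\to\cB$ is the space of maps of simplicial spaces $\cC_\bullet\to\cB_\bullet$. Here $\cC_j$ is the space of strings of $j$ composable morphisms, which is a finite complex up to homotopy, and $\cB_j$ is the space of functors $[j]\to\cB$. The simplicial space $\cB_\bullet$ is levelwise $(t+1)$-truncated and is $(t+3)$-coskeletal. So the space of functors is an end, over the finite category $\Delta_{\le t+3}$, of the $(t+1)$-truncated spaces $\Map(\cC_i,\cB_j)$. Such an end can be computed on a finite skeleton of the indexing category, so it commutes with filtered colimits in $\cB$. This proves the claim.

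Every small $\infty$-category is the localization of a poset at a set of morphisms \cite[Tag 02MD]{Ker}. Exhaust such a poset for $\cC$ by finite subposets $P$. Then $h\cC$ is the filtered colimit of the categories $h(P[\Sigma_P^{-1}])$, where $\Sigma_P$ is the set of inverted morphisms that lie in $P$. By compactness, the identity of $h\cC$ factors through a functor $\iota:h\cC\to h(P[\Sigma_P^{-1}])$ for some $P$.

Take $\lambda=\iota^*$, defined on the diagrams that invert $\Sigma_P$. Given $c$, choose $p\in P$ representing $\iota(c)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}.}\label{sec:proof}
Let $r=\dim G$. A torsion-free arithmetic subgroup of $G(\Q)$ acts freely and properly on the quotient of $G(\R)$ by a maximal compact subgroup. So it has a classifying space of dimension at most $r$.

Choose $k$ as in Proposition \ref{prop:lift}. By Lemma \ref{lem:presheaf}, choose $t\ge d+r$ so that
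\begin{equation}\label{eqn:truncate}
B\Aut(E_V^k)\to B\Aut(\tau_tE_V^k)
\end{equation}
is $(r+1)$-connected. Apply Lemma \ref{lem:poset} to $\cC=\cD_k^{\rm op}$, and let $p_0,p_1\in P$ correspond to the objects $*$ and $\R^d$. Set $X=u^*\tau_tE_V^k$. The object $*$ has no nontrivial endomorphisms, so $X(p_0)$ is canonically $\tau_tV$. Also $X(p_1)$ is the truncated spin frame bundle of $V$.

Each orientation-preserving diffeomorphism of $M$ is isotopic to one that fixes $x$, and its restriction to $V$ lifts to $\Diff^s(V)$. Let $\Delta<\pi_0\Aut(X)$ be the subgroup obtained in this way. The Zariski closure of its image in the automorphism group of
\[H_{\le d-1}(X(p_0);\Q)=H_{\le d-1}(M;\Q)\]
is $\bH_M$. Theorem \ref{thm:action} therefore provides a torsion-free arithmetic subgroup $\Ga<G(\Q)$ acting on some $Y\simeq X$.

Applying $\lambda$ gives a map $B\Ga\to B\Aut(\tau_tE_V^k)$. It lifts through (\ref{eqn:truncate}), and then Proposition \ref{prop:lift} gives a map $B\Ga\to B\Diff^s(V)$. Let $E^\circ\to B\Ga$ be the associated smooth $V$-bundle.

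The objects $*$ and $\R^d$ both lie in $\cD_1$. So the fiberwise $t$-truncations of $E^\circ$ and of its vertical spin frame bundle are the Borel constructions of $\Ga$ acting on $Y(p_0)$ and $Y(p_1)$. From $Y(p_0)$ we see that the monodromy is the inclusion of $\Ga$. The fixed vertex in $Y(p_1)$ gives a section of the truncated frame bundle, and this lifts to the frame bundle because $t\ge r$. A section of the frame bundle determines a trivial disk subbundle of $E^\circ$.

Finally, one-point compactification is a continuous homomorphism $\Diff(V)\to\Homeo(M)$. It turns $E^\circ$ into the required bundle $E$. \qed

\section{Applications to manifold bundles}\label{sec:app}

\subsection{Topological bundles and fibrations.}

\begin{proof}[Proof of Corollary \ref{cor:Wg}]
If $G_g$ is finite, take $\Ga$ trivial in (a). Otherwise the identity component of $\bH_{W_g}$ is $\Sp_{2g}$ or $\SO_{g,g}$, by Borel's density theorem. Apply Theorem \ref{thm:main} to this group, and intersect the resulting arithmetic subgroup with $G_g$ to get $\Ga_0$. Removing the trivial disk subbundle proves (a) for $\Ga_0$.

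For any $\Ga<G_g$, we then have a section over $B(\Ga\cap\Ga_0)$. The map $H^*(\Ga;\Q)\to H^*(\Ga\cap\Ga_0;\Q)$ is injective by transfer, and this gives (b). The statements for $W_g$ follow by gluing the disk back in. Those for the discrete groups follow from the Mather--Thurston theorem, which says that $B\Homeo^\delta\to B\Homeo$ is acyclic for compact manifolds, also relative to the boundary \cite{McD80}.
\end{proof}

For fibrations, no hypothesis on the dimension or on spin structures is needed. The following is an integral, virtual form of the splitting of Berglund--Zeman.

\begin{cor}
Let $X$ be a simply connected finite complex. Let $G$ be a connected reductive $\Q$-subgroup of the Zariski closure of the image of $\pi_0\Aut(X)$ in $\GL(H_*(X;\Q))$. Then an arithmetic subgroup of $G(\Q)$ acts on a space homotopy equivalent to $X$ and induces its given action on rational homology.
\end{cor}

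\begin{proof}
Choose $t\ge\dim X$ so that $B\Aut(X)\to B\Aut(\tau_tX)$ is $(\dim G+1)$-connected. Apply Theorem \ref{thm:action} to $\tau_tX$, with $P$ a point, and lift the resulting map $B\Ga\to B\Aut(\tau_tX)$. Then pull the associated fibration back to the universal cover of $B\Ga$.
\end{proof}

\subsection{Smooth bundles: proof of Theorem \ref{thm:smooth}.}
Let $\pi:E\to B$ be an oriented smooth $W_g$-bundle with monodromy in $\Ga$. Let $\cH$ be the local system $H^n(W_g;\Q)$. For a polynomial $c$ in the Pontryagin classes of the vertical tangent bundle, write $\kappa_c=\pi_!(c)$. Rationally, only $p_1,\dots,p_n$ can be nonzero, because this bundle has rank $2n$.

We use two standard results; see \cite[\S2]{ERW15}.
\begin{itemize}
\item By the family signature theorem, for $4i>2n$ the class $\kappa_{L_i}$ of the Hirzebruch polynomial $L_i$ is the pullback of a class $\sigma_i\in H^{4i-2n}(\Ga;\Q)$ that does not depend on the bundle. For $n$ odd, $\sigma_i$ is a nonzero multiple of $\ch_{2i-n}(\mathbb E)$. Here $\mathbb E$ is the complex vector bundle over $B\Ga$ associated to $\mathrm U(g)\simeq\Sp_{2g}(\R)$.
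\item By Borel's theorems \cite{Bor74,Bor81}, in a range of degrees that tends to infinity with $g$ and does not depend on the finite-index subgroup $\Ga$, the ring $H^*(\Ga;\Q)$ is polynomial on the $\sigma_i$, and $H^*(\Ga;\cH)=0$.
\end{itemize}

{\bf Part (a).} Suppose $B=B\Ga$ and the monodromy is the inclusion. Take $g\ge2$ so large that Borel's range includes degree $4n+4$. Let $v$ be the vertical Euler class divided by $\chi(W_g)\ne0$, so that $\pi_!(v)=1$.

The row $H^*(\Ga;\cH)$ of the Serre spectral sequence vanishes in our range. So each class in $H^{\le4n}(E;\Q)$ has the form $\pi^*a+\pi^*b\cdot v$. This applies to $v^2$ and to $p_1,\dots,p_n$. Let $R\subset H^*(\Ga;\Q)$ be the subring generated by the classes of degree at most $4n$. Then $\pi^*R+\pi^*R\cdot v$ is a ring that contains all the Pontryagin classes.

Hence $\sigma_i=\kappa_{L_i}\in R$ for all $i$. This is impossible for the polynomial generator $\sigma_i$ with $4n<4i-2n\le4n+4$. \qed

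\vspace{.1in}
{\bf Part (b).} From now on $n$ is odd. We start with a multilinear version of an argument of Grigoriev \cite{Gri17}.

\begin{lem}\label{lem:vanishing}
If $E$ contains a trivial $D^{2n}$-subbundle, then $\kappa_{L_{i_1}}\cdots\kappa_{L_{i_s}}=0$ whenever $\sum_l(i_l-n)>2gn^2$.
\end{lem}

\begin{proof}
Let $E'\to B$ be the complementary $W_{g,1}$-bundle, with a constant section in its boundary. The classes $p_j$ lift to $H^*(E',\partial E';\Q)$. In particular, they define classes relative to this section.

Consider the $m$-fold fiberwise smash power of $E'$. Since $W_{g,1}\simeq\bigvee_{2g}S^n$, its cohomology relative to the section is $H^{*-nm}(B;\cH^{\otimes m})$. Since $n$ is odd, the symmetric group acts by permuting the factors with a sign. The external power $p_j^{\times m}$ is invariant, so it lies in $H^*(B;\Lambda^m\cH)$. It therefore vanishes for $m>2g$.

Now take monomials $c_1,\dots,c_s$ in $p_1,\dots,p_n$. The product $\prod\kappa_{c_l}$ is the fiber integral of $c_1\times\cdots\times c_s$ over the $s$-fold fiber product of $E'$. Regard one factor of each $c_l$ as a class relative to the boundary, and the others as absolute classes. The product of the absolute classes is pulled back, along a diagonal map, from their external product. If there are more than $2gn$ of them, then some $p_j$ occurs more than $2g$ times, and the product is zero.

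Each monomial in $L_i$ has at least $i/n$ factors. So the number of absolute classes is at least $\sum_l(i_l/n-1)$, which exceeds $2gn$ by hypothesis.
\end{proof}

Set $a=\lfloor g/4\rfloor$ and
\[\omega=\ch_1(\mathbb E)\ch_3(\mathbb E)\cdots\ch_{2a-1}(\mathbb E)\in H^{2a^2}(\Ga;\Q).\]
The factors $\ch_k(\mathbb E)$ with $k>n$ are multiples of the classes $\sigma_i$ with $i-n=1,\dots,b$, where $b=(2a-1-n)/2$. For $g\ge70n^2$ we have $b\ge(g-5-2n)/4\ge0.98\,g/4$. So
\[1+2+\cdots+b>b^2/2>2gn^2.\]
By Lemma \ref{lem:vanishing}, $\omega$ pulls back to zero on $B\Diff_\partial^\Ga(W_{g,1})$.

It remains to find a cycle on which $\omega$ is nonzero. Let $F=\Q(\sqrt2,\sqrt{-1})$. Let $\psi$ be the diagonal Hermitian form on $F^{2a}$ with $a$ entries equal to $1$ and $a$ entries equal to $-\sqrt2$. The alternating form $\operatorname{Tr}_{F/\Q}(\sqrt{-1}\,\psi)$ has rank $8a\le2g$, so it gives an embedding $\SU(\psi)<\Sp_{2g}(\Q)$. The real points of $\SU(\psi)$, viewed as a group over $\Q$, are $\SU(a,a)\times\SU(2a)$. Hence a torsion-free finite-index subgroup of $\Ga\cap\SU(\psi)$ is cocompact in $\SU(a,a)$. Its locally symmetric space $Z$ is a compact complex manifold of dimension $a^2$ that maps to $B\Ga$.

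Over $Z$, the flat bundle with fiber $\C^{a,a}$ splits as a sum $\xi_+\oplus\xi_-$ of definite subbundles. Up to complex conjugation, $\mathbb E$ restricts to the sum of $\xi_+\oplus\overline{\xi_-}$ and a flat bundle. Flat complex bundles have trivial rational Chern classes. So $\ch_k(\mathbb E)|_Z=\pm2\ch_k(\xi_+)$ for odd $k$.

By Hirzebruch proportionality \cite{Hir58}, $\langle\omega,[Z]\rangle$ is a nonzero multiple of the corresponding characteristic number of the tautological bundle on the Grassmannian of $a$-planes in $\C^{2a}$. Up to a nonzero factor, that number is the coefficient of the Schur function of the $a\times a$ square in the product of the power sums of degrees $2a-1,2a-3,\dots,1$.

The only rim hook of length $2a-1$ in the square is its whole rim, and removing it leaves a smaller square. So the coefficient is $\pm1$ by the Murnaghan--Nakayama rule. Thus $\langle\omega,[Z]\rangle\ne0$. \qed

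\vspace{.1in}
By Corollary \ref{cor:Wg}(b), the geometric cycle $[Z]$ is in the image of $H_*(B\Homeo^\Ga_\partial(W_{g,1});\Q)$. We have just shown that it is not in the image of $H_*(B\Diff^\Ga_\partial(W_{g,1});\Q)$.

The spin hypothesis is essential to our argument only in Proposition \ref{prop:convergence}, where it lets us embed $K$ in a sphere. In dimension $4$ the tower is not known to us to converge. This leaves the following question.

\begin{qu}\label{qu}
Is a finite-index subgroup $\Ga$ as in Theorem \ref{thm:main} the monodromy of a topological bundle over $B\Ga$ when $M$ is simply connected but not spin? What if $M$ is a simply connected $4$-manifold?
\end{qu}

\end{document}
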